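# Extremal central sections of the regular simplex in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $1\le k<n$ we determine the smallest and the largest $k$-dimensional sections of the regular $n$-simplex through its centroid. The minimizers are exactly the sections parallel to a $k$-face, and the maximizers are exactly those containing $k$ vertices. The lower bound follows from a one-sided analogue of Vaaler's cube slicing theorem. We also prove the sharp bounds $e^{-m}\le f(0)\le (m+1)^{-1/2}$ for the density $f$ of any isotropic $m$-dimensional linear image of independent centered exponential variables.

## 1. Introduction

Let $\Delta_n=\operatorname{conv}(e_1,\dots,e_{n+1})\subset\mathbb R^{n+1}$. The simplex slicing problem asks for the extreme values of $\operatorname{vol}_k(\Delta_n\cap F)$, where $F$ is a $k$-dimensional affine subspace of $\operatorname{aff}\Delta_n$ through the centroid. See [NT] for a survey.

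### Previous results

*Maximal sections.* Webb found the maximum for $k=n-1$ [We1] and for $k=1,2$ [We2]. For general $k$, Dirksen [Di] used the Brascamp–Lieb inequality to obtain an asymptotically optimal bound, and the sharp bound under a restriction on the position of $F$.

*Minimal sections.* Filliman [Fi] expected the minimal hyperplane sections to be parallel to a facet. Brzezinski [Br] proved the conjectured bound up to a factor of about $1.27$, and Tang [Ta] proved it up to a factor $1-o(1)$. Ambrus and Gárgyán [AG] recently proved it exactly. The last two proofs analyze a one-dimensional Fourier integral and apply to $k=n-1$.

The case $k=1$ is elementary. For $k=2$, Filliman indicated the answer on the basis of a criticality criterion that Webb later showed to fail in general; see [AG, §1.1]. To my knowledge, the minimum was not known for $2\le k\le n-2$.

### New results

We solve both problems in all dimensions and codimensions.

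**Theorem 1.** *Let $1\le k<n$, and let $F$ be a $k$-dimensional affine subspace of $\operatorname{aff}\Delta_n$ containing the centroid. Then*
$$
\Big(\frac{k+1}{n+1}\Big)^{k}\frac{\sqrt{k+1}}{k!}\;\le\;\operatorname{vol}_k(\Delta_n\cap F)\;\le\;\frac1{k!}\sqrt{\frac{n+1}{n+1-k}} .
$$
*Equality holds on the left if and only if $F$ is parallel to a $k$-face of $\Delta_n$. It holds on the right if and only if $F$ contains $k$ vertices of $\Delta_n$.*

The lower bound is a special case of a more general inequality. Vaaler [Va] proved that every $k$-dimensional linear section of $[-1,1]^N$ has volume at least $2^k$. The following is the sharp one-sided counterpart.

**Theorem 2.** *For every linear subspace $H\subset\mathbb R^N$ of dimension $k\ge1$,*
$$
\operatorname{vol}_k\big(H\cap[-1,\infty)^N\big)\;\ge\;\frac{(k+1)^{k+1/2}}{k!}.
$$
*Equality holds if and only if $H=\{x:\operatorname{supp}x\subset I,\ \sum_jx_j=0\}$ for a set $I$ of $k+1$ indices.*

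Equivalently, if $v_1,\dots,v_N$ span $\mathbb R^k$, then
$$
\operatorname{vol}_k\{x:\langle v_j,x\rangle\le1\text{ for all }j\}\;\ge\;\frac{(k+1)^{k+1/2}}{k!}\,\det\Big(\sum_jv_jv_j^T\Big)^{-1/2}.
$$
No symmetry or centering is assumed.

Our third result is the probabilistic form of the problem. Let $Y_1,\dots,Y_N$ be independent exponential variables of mean $1$.

**Theorem 3.** *Let $m\ge1$, and let $u_1,\dots,u_N\in\mathbb R^m$ satisfy $\sum_ju_ju_j^T=I_m$. Let $f$ be the log-concave density of $\sum_j(Y_j-1)u_j$. Then*
$$
e^{-m}\le f(0)\le\frac1{\sqrt{m+1}} .
$$
*Equality holds on the left if and only if the nonzero $u_j$ form an orthonormal basis. It holds on the right if and only if exactly $m+1$ of the $u_j$ are nonzero and their sum is zero. Moreover, with $\tau=\max_j|u_j|^2$,*
$$
f(0)\ge(2\pi)^{-m/2}e^{-m\tau/12}.
$$

For $m=1$, the bound $f(0)\ge1/e$ is Tang's theorem [Ta]. For general $m$, Barvinok and Rudelson [BR] obtained $(2\pi e)^{-m/2-o(m)}\le f(0)\le 1.19^m$.

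The lower bound $e^{-m}$ fails for general isotropic log-concave densities, as the uniform density on a cube shows. The upper bound could also be deduced, through Ball's bodies, from the strong slicing conjecture, a proof of which was announced in [OAI]. Our proof is elementary and independent of that work.

In Section 6 we apply Theorem 3 to the Barvinok–Rudelson formula for the volume of a polytope. Its approximation factor improves from about $4.89^m$ to $e^m/\sqrt{m+1}$.

### Method

The main new step is Proposition 6. We parametrize the whole positive orthant by multiplying the points of one section, coordinatewise, by exponentials of normal vectors. The total mass of the exponential measure then becomes an integral over the section. The Brascamp–Lieb inequality bounds the mass of each fibre from above, and so bounds the section from below.

This estimate is exact for simplices. To get Theorem 2, we apply it at a center chosen by a fixed point argument.

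## 2. Preliminaries

Write $\mathbf 1=(1,\dots,1)$. For a linear subspace $H\subset\mathbb R^N$, put
$$
P_H=(\mathbf 1+H)\cap(0,\infty)^N .
$$
Integrals over $P_H$ are taken with respect to Lebesgue measure on $\mathbf 1+H$, which is a unit point mass if $H=\{0\}$. The volume in Theorem 2 equals $\operatorname{vol}_kP_H$.

In the setting of Theorem 3, let $U$ be the $N\times m$ matrix with rows $u_j$, and let $H=\ker U^T$. The columns of $U$ form an orthonormal basis of $H^\perp$, so Fubini's theorem gives
$$
f(0)=\int_{P_H}e^{-\sum_jx_j}\,dx. \tag{1}
$$

### Decompositions of the identity

Let $\theta_j\in\mathbb R^d$ be unit vectors and let $c_j>0$ satisfy $\sum_jc_j\theta_j\theta_j^T=I_d$. Taking traces gives $\sum_jc_j=d$. Ball's form [Ba] of the Brascamp–Lieb inequality [BL] states that, for nonnegative integrable $g_j$,
$$
\int_{\mathbb R^d}\prod_jg_j(\langle\theta_j,y\rangle)^{c_j}\,dy\le\prod_j\Big(\int_{\mathbb R}g_j\Big)^{c_j}. \tag{2}
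$$

We also use two standard determinant inequalities. For positive definite $A$ and for $t_j>0$,
$$
\det A\le\prod_j\langle A\theta_j,\theta_j\rangle^{c_j}, \tag{3}
$$
$$
\det\Big(\sum_jt_jc_j\theta_j\theta_j^T\Big)\ge\prod_jt_j^{c_j}. \tag{4}
$$
For (3), write $\log\det A=\sum_jc_j\langle(\log A)\theta_j,\theta_j\rangle$ and use the concavity of the logarithm. For (4), take an orthonormal eigenbasis $(\xi_i)$ of the matrix. By the weighted AM–GM inequality, its $i$th eigenvalue $\sum_jt_jc_j\langle\theta_j,\xi_i\rangle^2$ is at least $\prod_jt_j^{c_j\langle\theta_j,\xi_i\rangle^2}$. Now multiply over $i$.

### The remainder in Stirling's formula

Binet's second formula [WW, §12.32] states that, for $x>0$,
$$
\Gamma(x)=\sqrt{2\pi}\,x^{x-1/2}e^{-x}e^{\rho(1/x)},\qquad
\rho(t)=2\int_0^\infty\frac{\arctan(ty)}{e^{2\pi y}-1}\,dy. \tag{5}
$$
The function $\rho$ is smooth and strictly increasing on $[0,\infty)$. From $\int_0^\infty y(e^{2\pi y}-1)^{-1}dy=1/24$ and $\Gamma(1)=1$ we get
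$$
0\le\rho(t)\le t/12,\qquad \rho(1)=1-\tfrac12\log2\pi. \tag{6}
$$

Define
$$
\psi(t)=t\rho(t),\qquad w(t)=e^{2\psi'(t)}\qquad(t\ge0).
$$
Differentiation under the integral sign gives
$$
\psi''(t)=4\int_0^\infty\frac{y}{(1+t^2y^2)^2}\,\frac{dy}{e^{2\pi y}-1}.
$$
Hence
$$
0<\psi''(t)\le\frac16\quad(t\ge0),\qquad\quad \psi''(t)<\frac1{2t}\quad(t>0). \tag{7}
$$
The last bound uses $e^{2\pi y}-1>2\pi y$ and $\int_0^\infty(1+t^2y^2)^{-2}dy=\pi/(4t)$.

Finally, set $\Psi(0)=0$ and
$$
\Psi(t)=\sup_{\ell>0}\ \ell\Big[\frac12\log\frac{et}{\ell}+\rho(\ell)\Big]\in(0,\infty]\qquad(t>0). \tag{8}
$$

**Lemma 4.** *For every $\tau\ge0$,*
$$
\Psi\Big(\frac{\tau}{w(\tau)}\Big)=\frac\tau2\big(1-\log w(\tau)\big)+\psi(\tau).
$$

*Proof.* The case $\tau=0$ is trivial. The function of $\ell$ in (8) has derivative $\frac12\log(t/\ell)+\psi'(\ell)$, so it is strictly concave by (7). For $t=\tau/w(\tau)$ the derivative vanishes at $\ell=\tau$. The supremum is therefore attained there. ∎

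**Lemma 5.** *Let $\tau>0$ and $t=\tau/w(\tau)$. Then $\Psi(\lambda t)\le\lambda\Psi(t)$ for $0\le\lambda\le1$, with strict inequality if $0<\lambda<1$.*

*Proof.* Let $0<\lambda<1$. By continuity, $\lambda t=\tau'/w(\tau')$ for some $\tau'>0$. So the supremum defining $\Psi(\lambda t)$ is attained, at a point that we write as $\lambda\ell$. Since $\rho(\lambda\ell)<\rho(\ell)$,
$$
\Psi(\lambda t)=\lambda\ell\Big[\frac12\log\frac{et}\ell+\rho(\lambda\ell)\Big]<\lambda\Psi(t).\qquad∎
$$

## 3. The main inequality

**Proposition 6.** *Let $U$ be any $N\times m$ matrix of rank $m\ge1$, with rows $u_1,\dots,u_N$, and let $H=\ker U^T$. For every $b\in\mathbb R^N$,*
$$
\int_{P_H}e^{-\langle b,x-\mathbf 1\rangle}\,dx\;\ge\;e^N\Big(\frac e{2\pi}\Big)^{m/2}\sqrt{\det U^TU}\;\exp\Big(-\sum_{j=1}^N\Psi(|u_j|^2)\Big).
$$

*Proof.* Write $\Psi_j=\Psi(|u_j|^2)$. We may assume that all $\Psi_j$ are finite.

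**Step 1: an exact identity.** Fix $a\in\mathbb R^N$. For $y\in\mathbb R^m$ put $\zeta_j=\langle u_j,y\rangle+a_j$, and define
$$
\Theta:P_H\times\mathbb R^m\to(0,\infty)^N,\qquad \Theta(x,y)=(x_je^{\zeta_j})_{j=1}^N .
$$

This map is a bijection. That is a form of Birch's theorem [Bi], and we recall the proof. Given $\xi\in(0,\infty)^N$, the equation $\Theta(x,y)=\xi$ forces $x_j=\xi_je^{-\zeta_j}$. This $x$ lies in $P_H$ if and only if $\sum_j(x_j-1)u_j=0$, that is, if and only if $y$ is a critical point of
$$
y\mapsto\sum_j\Big(\xi_je^{-a_j-\langle u_j,y\rangle}+\langle u_j,y\rangle\Big).
$$
The $j$th summand is a strictly convex function of $\langle u_j,y\rangle$ that tends to $+\infty$ at $\pm\infty$. Since the $u_j$ span $\mathbb R^m$, the sum is strictly convex and coercive. It therefore has exactly one critical point.

Let $X=\operatorname{diag}(x)$ and
$$
A(x)=U^TXU=\sum_jx_ju_ju_j^T .
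$$
The differential of $\Theta$ is
$$
H\times\mathbb R^m\ni(h,\eta)\mapsto\operatorname{diag}(e^{\zeta_j})\,(h+XU\eta).
$$
The map $(h,\eta)\mapsto h+XU\eta$ is block triangular with respect to $\mathbb R^N=H\oplus H^\perp$. The columns of $U(U^TU)^{-1/2}$ form an orthonormal basis of $H^\perp$. So the absolute Jacobian of $\Theta$ is
$$
e^{\sum_j\zeta_j}\,\frac{\det A(x)}{\sqrt{\det U^TU}}>0 .
$$

Let $\varphi(t)=e^t-1-t\ge0$. Since $x-\mathbf 1$ is orthogonal to $Uy$, we have $\langle x-\mathbf 1,\zeta\rangle=\langle x-\mathbf 1,a\rangle$. Hence
$$
\sum_j(\zeta_j-x_je^{\zeta_j})=-N-\langle a+\mathbf 1,x-\mathbf 1\rangle-\sum_jx_j\varphi(\zeta_j).
$$
Substituting $\xi=\Theta(x,y)$ in $\int_{(0,\infty)^N}e^{-\sum_j\xi_j}d\xi=1$ now gives
$$
e^N\sqrt{\det U^TU}=\int_{P_H}e^{-\langle a+\mathbf 1,x-\mathbf 1\rangle}\,\Omega_a(x)\,dx, \tag{9}
$$
where
$$
\Omega_a(x)=\det A(x)\int_{\mathbb R^m}\exp\Big(-\sum_jx_j\,\varphi(\langle u_j,y\rangle+a_j)\Big)dy .
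$$

**Step 2: the fibre estimate.** We claim that, for all $a\in\mathbb R^N$ and $x\in P_H$,
$$
\Omega_a(x)\le\Big(\frac{2\pi}e\Big)^{m/2}\exp\Big(\sum_jx_j\Psi_j\Big). \tag{10}
$$
An index with $u_j=0$ contributes a factor at most $1$ on the left and a factor $1$ on the right. We therefore omit such indices in this step.

Write $A=A(x)$ and
$$
\ell_j=\langle A^{-1}u_j,u_j\rangle,\qquad \theta_j=\ell_j^{-1/2}A^{-1/2}u_j,\qquad c_j=x_j\ell_j .
$$
The $\theta_j$ are unit vectors, $\sum_jc_j\theta_j\theta_j^T=I_m$, and $\langle A\theta_j,\theta_j\rangle=|u_j|^2/\ell_j$.

Put $g_j(t)=\exp\big(-\varphi(\sqrt{\ell_j}\,t+a_j)/\ell_j\big)$. For $\nu>0$ we have $\int_{\mathbb R} e^{-\nu\varphi(t)}dt=e^\nu\nu^{-\nu}\Gamma(\nu)$. Taking $\nu=1/\ell_j$ and using (5), we find
$$
\int_{\mathbb R}g_j=\sqrt{2\pi}\,e^{\rho(\ell_j)},
$$
which does not depend on $a_j$.

Substitute $y=A^{-1/2}\eta$ and apply (2) and (3):
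$$
\Omega_a(x)=\sqrt{\det A}\int_{\mathbb R^m}\prod_jg_j(\langle\theta_j,\eta\rangle)^{c_j}\,d\eta
\le\prod_j\Big(\sqrt{\frac{2\pi|u_j|^2}{\ell_j}}\;e^{\rho(\ell_j)}\Big)^{c_j}.
$$
Since $\sum_jc_j=m$, this reads
$$
\log\Omega_a(x)\le\frac m2\log\frac{2\pi}e+\sum_jx_j\,\ell_j\Big[\frac12\log\frac{e|u_j|^2}{\ell_j}+\rho(\ell_j)\Big].
$$
By the definition (8) of $\Psi$, this proves (10).

**Step 3: the choice of $a$.** Take $a_j=b_j-1+\Psi_j$ and insert (10) into (9). We obtain
$$
e^N\sqrt{\det U^TU}\le\Big(\frac{2\pi}e\Big)^{m/2}e^{\sum_j\Psi_j}\int_{P_H}e^{-\langle b,x-\mathbf 1\rangle}dx.\qquad∎
$$

### Proof of the lower bounds in Theorem 3

Here $U^TU=I_m$, so $\sum_j|u_j|^2=m$ and $0<\tau\le1$. Apply Proposition 6 with $b=\mathbf 1$ to the matrix $w(\tau)^{-1/2}U$. By (1) and Lemmas 5 and 4,
$$
\begin{aligned}
\log f(0)&\ge\frac m2\log\frac{e}{2\pi w(\tau)}-\sum_j\Psi\Big(\frac{|u_j|^2}{w(\tau)}\Big)\\
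&\ge\frac m2\log\frac{e}{2\pi w(\tau)}-\frac m\tau\,\Psi\Big(\frac\tau{w(\tau)}\Big)
=-\frac m2\log2\pi-m\rho(\tau).
\end{aligned}
$$
Both lower bounds now follow from (6) and $\rho(\tau)\le\rho(1)$.

If $f(0)=e^{-m}$, then $\tau=1$, and the strict part of Lemma 5 gives $|u_j|\in\{0,1\}$ for all $j$. So exactly $m$ of the $u_j$ are nonzero. They are orthonormal because $\sum_ju_ju_j^T=I_m$. The converse is immediate. ∎

## 4. Proof of Theorem 2

We may assume that $P_H$ is bounded, since otherwise its volume is infinite. We may also delete the coordinates that vanish identically on $H$, since this does not change the volume.

Write $H=V\mathbb R^k$, where the $N\times k$ matrix $V$ has nonzero rows $v_j$. Put
$$
s_j(x)=1+\langle v_j,x\rangle,\qquad K=\{x\in\mathbb R^k:s_j(x)>0\text{ for all }j\}.
$$
Then $K$ is bounded, so $m:=N-k\ge1$. Also
$$
\operatorname{vol}_kP_H=\sqrt{\det V^TV}\,\operatorname{vol}_kK. \tag{11}
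$$

**Step 1: choosing a center.** We use a weighted version of Vaidya's volumetric center [Vd]. For $\omega\in(0,\infty)^N$ and $x\in K$, let
$$
B_\omega(x)=\sum_j\frac{v_jv_j^T}{\omega_js_j(x)^2}.
$$
By the Cauchy–Binet formula,
$$
\det B_\omega(x)=\sum_{|I|=k}\det\big((v_i)_{i\in I}\big)^2\prod_{i\in I}\omega_i^{-1}s_i(x)^{-2}.
$$
Each nonzero term is strictly convex in $x$. The sum tends to infinity at $\partial K$, because every $v_j$ belongs to a basis and all $s_i$ are bounded on $K$. Hence $\det B_\omega$ has a unique minimizer $x(\omega)\in K$.

When $\omega$ ranges over a compact set, the functions $\det B_\omega$ are comparable up to constant factors. Their minimizers therefore stay in a compact subset of $K$. By uniqueness, $x(\omega)$ is continuous in $\omega$.

It follows that the numbers
$$
\Sigma_j(\omega)=\frac{\langle B_\omega(x(\omega))^{-1}v_j,v_j\rangle}{\omega_j\,s_j(x(\omega))^2}
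$$
are continuous in $\omega$. They lie in $(0,1]$, since they are the positive diagonal entries of an orthogonal projection. By Brouwer's theorem, the map
$$
[0,1]^N\ni\sigma\mapsto\Sigma\big(w(1-\sigma_1),\dots,w(1-\sigma_N)\big)\in[0,1]^N
$$
has a fixed point $\sigma$. For this $\sigma$, set
$$
\tau_j=1-\sigma_j,\quad \omega_j=w(\tau_j),\quad x_*=x(\omega),\quad s_j=s_j(x_*),\quad z_j=v_j/s_j .
$$

A linear change of coordinates in $\mathbb R^k$ leaves $H$, $\sigma_j$ and $s_j$ unchanged, so we may assume that $B_\omega(x_*)=I_k$. Then
$$
\sum_j\frac{z_jz_j^T}{\omega_j}=I_k,\qquad \sigma_j=\frac{|z_j|^2}{\omega_j},\qquad \sum_j\sigma_jz_j=0. \tag{12}
$$
The last identity is the equation $\nabla\log\det B_\omega(x_*)=0$. Taking traces in the first gives $\sum_j\sigma_j=k$ and $\sum_j\tau_j=m$.

**Step 2: $\sigma_j\le k/(k+1)$ for all $j$.** Let $O_1$ be the $N\times k$ matrix with rows $z_j/\sqrt{\omega_j}$. Its columns are orthonormal. Complete it to an orthogonal matrix $O=(O_1\ O_2)$, and let $q_j\in\mathbb R^m$ be the rows of $O_2$. Then $|q_j|^2=\tau_j$.

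By (12), the vector $(\sigma_j\sqrt{\omega_j})_j$ is orthogonal to the columns of $O_1$. So it equals $O_2y$ for some $y$ with $|y|^2=\sum_i\sigma_i^2\omega_i$. The Cauchy–Schwarz inequality gives
$$
\sigma_j^2\omega_j\le\tau_j\sum_i\sigma_i^2\omega_i. \tag{13}
$$

The function $t\mapsto t\,w(1-t)$ is increasing on $(0,1]$, because its logarithmic derivative $1/t-2\psi''(1-t)$ is positive by (7). Choose $j$ with $\sigma_j$ maximal. Then $\sigma_i\omega_i\le\sigma_j\omega_j$ for all $i$, so $\sum_i\sigma_i^2\omega_i\le k\sigma_j\omega_j$. Now (13) gives $\sigma_j\le k(1-\sigma_j)$. Therefore
$$
0<\sigma_i\le\frac k{k+1}\qquad\text{for all }i. \tag{14}
$$

**Step 3: applying Proposition 6 at $x_*$.** Let $W=\operatorname{diag}(\omega_j)$, $Z=W^{1/2}O_1$ and $U=W^{-1/2}O_2$. The rows of $Z$ are the $z_j$, and the rows of $U$ satisfy $|u_j|^2=\tau_j/w(\tau_j)$. Since $U^TZ=0$, the subspace $H'=\ker U^T$ equals $Z\mathbb R^k$.

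We have $s_j(x_*+y)=s_j\,(1+\langle z_j,y\rangle)$. So $y\mapsto\mathbf 1+Zy$ maps $K-x_*$ onto $P_{H'}$, and
$$
\operatorname{vol}_kP_{H'}=\sqrt{\det Z^TZ}\,\operatorname{vol}_kK .
$$
The matrix $Z^TZ$ is the upper left block of $O^TWO$, and $U^TU$ is the lower right block of its inverse. Jacobi's complementary minor identity gives
$$
\det Z^TZ=\det W\cdot\det U^TU .
$$

Proposition 6 with $b=0$ and Lemma 4 now yield
$$
\begin{aligned}
\log\operatorname{vol}_kK&\ge N+\frac m2\log\frac e{2\pi}-\frac12\sum_j\log\omega_j-\sum_j\Big[\frac{\tau_j}2(1-\log\omega_j)+\psi(\tau_j)\Big]\\
&=N-\frac m2\log2\pi-\frac12\sum_j\sigma_j\log\omega_j-\sum_j\psi(\tau_j).
\end{aligned}
$$
By (6), $N-\frac m2\log2\pi=k+\rho(1)\sum_j\tau_j$. Define
$$
\delta(t)=(1-t)\rho(1)-\psi(1-t)\qquad(0\le t\le1).
$$
We have shown that
$$
\log\operatorname{vol}_kK\ge k+\sum_j\delta(\sigma_j)-\frac12\sum_j\sigma_j\log\omega_j. \tag{15}
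$$

**Step 4: returning to the original point.** We have $V^TV=\sum_j(s_j^2\omega_j)\,z_jz_j^T/\omega_j$. By (4) and (12),
$$
\frac12\log\det V^TV\ge\sum_j\sigma_j\log s_j+\frac12\sum_j\sigma_j\log\omega_j. \tag{16}
$$
Since $1-1/s_j=\langle z_j,x_*\rangle$, the last identity in (12) gives
$$
\sum_j\sigma_j\log s_j\ge\sum_j\sigma_j\Big(1-\frac1{s_j}\Big)=0, \tag{17}
$$
with equality only if all $s_j=1$. Combining (11), (15), (16) and (17), we get
$$
\log\operatorname{vol}_kP_H\ge k+\sum_j\delta(\sigma_j).
$$

By (7), $\delta$ is strictly concave, and $\delta(0)=0$. So $\delta(t)/t$ is strictly decreasing on $(0,1]$. From (14) and $\sum_j\sigma_j=k$ we obtain
$$
\sum_j\delta(\sigma_j)\ge(k+1)\,\delta\Big(\frac k{k+1}\Big)=\rho(1)-\rho\Big(\frac1{k+1}\Big), \tag{18}
$$
with equality only if every $\sigma_j$ equals $k/(k+1)$. Finally, (5) at $x=k+1$ and (6) give
$$
k+\rho(1)-\rho\Big(\frac1{k+1}\Big)=\log\frac{(k+1)^{k+1/2}}{k!}.
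$$
This proves the inequality.

**Equality.** Equality in (18) forces $N=k+1$. Equality in (17) forces $z_j=v_j$, and then (12) gives $\sum_jv_j=0$. So $H=\mathbf 1^\perp\subset\mathbb R^{k+1}$. Restoring the deleted coordinates gives the stated form of $H$.

Conversely, for such $H$ the closure of $P_H$ is congruent to $(k+1)\Delta_k$, which has volume $(k+1)^{k+1/2}/k!$. ∎

## 5. The upper bound in Theorem 3

Like Dirksen [Di], we apply (2) to exponential functions. To get a sharp bound for every subspace, we first optimize the rates of the exponentials. The resulting expression is controlled by a scalar inequality.

For $p\ge0$ and $q>0$, put
$$
D(p,q)=p\log(p/q)-p+q ,
$$
with $0\log0=0$. This is nonnegative and vanishes only when $p=q$. We will use the formula
$$
D(1,1+x)=\int_0^x\frac{y\,dy}{1+y}=x^2\int_0^1\frac{t\,dt}{1+tx}\qquad(x>-1). \tag{19}
$$
Define
$$
C(\sigma,s)=\sigma\log\sigma-2\sigma\log s+2(s-\sigma)=D(\sigma,s)-\sigma\log s+s-\sigma .
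$$

**Lemma 7.** *Let $0<a<1$, $R=(1-a)^2/a$ and $\beta=D(1,a)=a-1-\log a$. Suppose that $s>0$ and $p:=(1-s)^2/R\le\sigma\le1$. Then*
$$
C(\sigma,s)\ge a(1-\sigma)+\beta p,
$$
*with equality only if $\sigma=s=a$ or $\sigma=s=1$.*

*Proof.* The difference of the two sides is $D(\sigma,s)+L(\sigma)$, where $L$ is the affine function
$$
L(t)=t\,(a-1-\log s)+s-a-\beta p .
$$
Direct substitution gives
$$
L(p)=(p-a)\log(a/s)+D(a,s),\qquad L(1)=D(1,s)-\beta p .
$$

*Case $s<1$.* The number $p-a=\big((1-s)^2-(1-a)^2\big)/R$ has the sign of $a-s$. Hence $L(p)\ge D(a,s)\ge0$. By (19), $D(1,s)>(1-s)^2/2$ and $\beta\le(1-a)^2/(2a)=R/2$. Hence $L(1)>0$. Since $\sigma\in[p,1]$, we get $L(\sigma)\ge0$. Equality requires $\sigma=p$ and $s=a$, and then $\sigma=a$.

*Case $s=1$.* Here $L(\sigma)=(1-a)(1-\sigma)\ge0$, with equality only if $\sigma=1$.

*Case $s>1$.* Both $L$ and $D(\cdot,s)$ are decreasing on $[0,1]$, so the difference is at least $2D(1,s)-\beta p$. Since $0<s-1\le\sqrt R$, formula (19) gives $D(1,s)\ge p\,D(1,1+\sqrt R)$. Write $a=e^{-r}$, so that $\sqrt R=2\sinh(r/2)\ge r$. Then
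$$
2D(1,1+\sqrt R)\ge\int_0^r\frac{2y\,dy}{1+y}\ge\int_0^r\min(y,1)\,dy>\int_0^r(1-e^{-y})\,dy=\beta .
$$
As $p>0$, the difference is strictly positive. ∎

**Proof of the upper bound.** Let $H$ be as in (1), let $\Pi$ be the orthogonal projection onto $H$, and put $\sigma_j=|\Pi e_j|^2$. Then $\sum_j(1-\sigma_j)=m$.

Let $s\in P_H$ minimize $x\mapsto\sum_jD(\sigma_j,x_j)$. A minimizer exists: if $\sigma_j>0$, the $j$th term tends to infinity as $x_j\to0$ or $x_j\to\infty$, and if $\sigma_j=0$, then $x_j\equiv1$ on $P_H$. At the minimizer, the gradient $(1-\sigma_j/s_j)_j$ is orthogonal to $H$. Hence
$$
\sum_jx_j=\sum_j\frac{\sigma_jx_j}{s_j}+\sum_j(s_j-\sigma_j)\qquad\text{for all }x\in P_H .
$$

Apply (2) in $H$, over the indices with $\sigma_j>0$, with
$$
c_j=\sigma_j,\qquad\theta_j=\frac{\Pi e_j}{\sqrt{\sigma_j}},\qquad g_j(t)=e^{-(1+\sqrt{\sigma_j}\,t)/s_j}\,1_{\{1+\sqrt{\sigma_j}\,t>0\}} .
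$$
Since $\int g_j=s_j/\sqrt{\sigma_j}$, formula (1) gives
$$
f(0)\le e^{\sum_j(\sigma_j-s_j)}\prod_{\sigma_j>0}\Big(\frac{s_j}{\sqrt{\sigma_j}}\Big)^{\sigma_j}.
$$
Equivalently,
$$
-2\log f(0)\ge\sum_jC(\sigma_j,s_j). \tag{20}
$$

If $s=\mathbf 1$, then $C(\sigma_j,1)\ge1-\sigma_j$, so the right side of (20) is at least $m>\log(m+1)$.

Otherwise let $R=|\mathbf 1-s|^2>0$, and choose $a\in(0,1)$ with $(1-a)^2/a=R$. The numbers $p_j=(1-s_j)^2/R$ sum to $1$. Since $\mathbf 1-s\in H$, we have $1-s_j=\langle\mathbf 1-s,\Pi e_j\rangle$, so $p_j\le\sigma_j$ by the Cauchy–Schwarz inequality. Lemma 7 and (20) give
$$
-2\log f(0)\ge am+\beta=\log(m+1)+D\big(1,a(m+1)\big)\ge\log(m+1).
$$

Suppose that equality holds. Then $a=1/(m+1)$, and each pair $(\sigma_j,s_j)$ equals $(a,a)$ or $(1,1)$. Let $J$ be the set of indices of the first kind. From $|J|(1-a)=m$ we get $|J|=m+1$. The subspace $H$ contains $e_j$ for each $j\notin J$, and it contains $\mathbf 1-s=(1-a)\sum_{j\in J}e_j$. Comparing dimensions,
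$$
H=\operatorname{span}\Big(\{e_j:j\notin J\}\cup\Big\{\sum_{j\in J}e_j\Big\}\Big),\qquad|J|=m+1. \tag{21}
$$
Since $H=\ker U^T$, this is the condition stated in Theorem 3.

Conversely, if (21) holds, then (1) gives $f(0)=\sqrt{m+1}\int_0^\infty e^{-(m+1)t}dt=(m+1)^{-1/2}$. ∎

## 6. Sections of the simplex and volumes of polytopes

### Proof of Theorem 1

Let $N=n+1$.

For the lower bound, write $F=\frac1N\mathbf 1+H$, where $H\subset\mathbf 1^\perp$ has dimension $k$. Then $\Delta_n\cap F$ is the closure of $\frac1NP_H$, so Theorem 2 gives the stated bound. The equality cases in Theorem 2 are exactly the direction spaces of the $k$-faces of $\Delta_n$.

For the upper bound, let $E=\operatorname{span}F$. This subspace has codimension $m=n-k$ and contains $\mathbf 1$, so $P_E=E\cap(0,\infty)^N$. As in [We1], we slice $P_E$ by the level sets of $\sum_jx_j$. The gradient of this function in $E$ has length $\sqrt N$, so
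$$
\int_{P_E}e^{-\sum_jx_j}dx=\frac{\operatorname{vol}_k(\Delta_n\cap F)}{\sqrt N}\int_0^\infty t^ke^{-t}dt=\frac{k!}{\sqrt{n+1}}\operatorname{vol}_k(\Delta_n\cap F).
$$
By (1) and Theorem 3, the left side is at most $(n+1-k)^{-1/2}$, with equality exactly when $E$ has the form (21). Since $\mathbf 1\in E$, this happens if and only if $E$, and hence $F$, contains $N-m-1=k$ of the vertices $e_j$. ∎

### Volumes of polytopes

Let $P=\{x\in[0,\infty)^N:Ax=b\}$, where $A$ is an $m\times N$ matrix of rank $m<N$. Assume that $P$ is bounded and contains a point with all coordinates positive. Let $z$ be its analytic center, the maximizer of $\prod_jx_j$ on $P$. Put
$$
B=A\operatorname{diag}(z),\qquad\mathcal E=e^Nz_1\cdots z_N\sqrt{\frac{\det AA^T}{\det BB^T}} .
$$
Barvinok and Rudelson [BR] showed that $\mathcal E$ determines $\operatorname{vol}_{N-m}P$ within a factor $4.89^m$ for large $m$.

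**Corollary 8.** *Let $\tau$ be the largest diagonal entry of $B^T(BB^T)^{-1}B$. Then*
$$
\max\Big\{e^{-m},\ (2\pi)^{-m/2}e^{-m\tau/12}\Big\}\le\frac{\operatorname{vol}_{N-m}P}{\mathcal E}\le\frac1{\sqrt{m+1}} .
$$

*Proof.* By an identity of Barvinok and Hartigan [BH] (see [BR, (3.1.2)]), the density of $BY$ at its mean $b$ equals
$$
\frac{\operatorname{vol}_{N-m}P}{e^Nz_1\cdots z_N\sqrt{\det AA^T}} .
$$
Hence $\operatorname{vol}_{N-m}P=\mathcal E f(0)$, where the $u_j$ are the columns of $(BB^T)^{-1/2}B$. Apply Theorem 3. ∎

For example, let $\mathcal B_q$ be the Birkhoff polytope of $q\times q$ doubly stochastic matrices, with $q\ge2$. Here $N=q^2$ and $m=2q-1$. By symmetry, $z_j=1/q$ and $\tau=m/N$, so $m\tau<4$. Therefore
$$
\operatorname{vol}\mathcal B_q\ge\frac{e^{q^2-1/3}}{(2\pi)^{q-1/2}\,q^{(q-1)^2}} .
$$
This holds for every $q\ge2$, and it differs from the asymptotic formula of Canfield and McKay [CM] only by the constant factor $e^{2/3}$.

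## References

[AG] G. Ambrus and B. Gárgyán, *Minimal central slices of the regular simplex*, arXiv:2609.12714.

[Ba] K. Ball, *Volumes of sections of cubes and related problems*, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1376, Springer, 1989, 251–260.

[BH] A. Barvinok and J. A. Hartigan, *Maximum entropy Gaussian approximations for the number of integer points and volumes of polytopes*, Adv. in Appl. Math. 45 (2010), 252–289.

[BR] A. Barvinok and M. Rudelson, *A quick estimate for the volume of a polyhedron*, arXiv:2112.06322.

[Bi] M. W. Birch, *Maximum likelihood in three-way contingency tables*, J. Roy. Statist. Soc. Ser. B 25 (1963), 220–233.

[BL] H. J. Brascamp and E. H. Lieb, *Best constants in Young's inequality, its converse, and its generalization to more than three functions*, Adv. Math. 20 (1976), 151–173.

[Br] P. Brzezinski, *Volume estimates for sections of certain convex bodies*, Math. Nachr. 286 (2013), 1726–1743.

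[CM] E. R. Canfield and B. D. McKay, *The asymptotic volume of the Birkhoff polytope*, Online J. Anal. Comb. 4 (2009).

[Di] H. Dirksen, *Sections of the regular simplex – volume formulas and estimates*, Math. Nachr. 290 (2017), 2567–2584.

[Fi] P. Filliman, *The volume of duals and sections of polytopes*, Mathematika 39 (1992), 67–80.

[NT] P. Nayar and T. Tkocz, *Extremal sections and projections of certain convex bodies: a survey*, arXiv:2210.00885.

[OAI] OpenAI, *A sharp entropy bound and the simplex inequality for isotropic constants*, preprint, October 2026, github.com/openai/math.

[Ta] C. Tang, *Simplex slicing: an asymptotically-sharp lower bound*, arXiv:2403.13224.

[Va] J. D. Vaaler, *A geometric inequality with applications to linear forms*, Pacific J. Math. 83 (1979), 543–553.

[Vd] P. M. Vaidya, *A new algorithm for minimizing convex functions over convex sets*, Math. Programming 73 (1996), 291–341.

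[We1] S. Webb, *Central slices of the regular simplex*, Geom. Dedicata 61 (1996), 19–28.

[We2] S. Webb, *Central slices of the regular simplex*, PhD thesis, University College London, 1996.

[WW] E. T. Whittaker and G. N. Watson, *A Course of Modern Analysis*, 4th ed., Cambridge University Press, 1927.
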